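\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\pF}{p_{\mathrm F}}
\newcommand{\Vn}{V_{\mathrm n}}
\newcommand{\reg}{\Phi^{\mathrm{reg}}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}

\title{Semiclassical Dynamics of Large Atoms and Molecules with Point Nuclei}
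\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a neutral atom or molecule with $N$ electrons, point nuclei and unregularized Coulomb interaction, which starts in its ground state and is driven by an external field of the same order in $N$ as the internal ones. As $N\to\infty$, its one-particle density matrix is shown to follow, in trace norm, the Vlasov--Poisson equation with attractive point charges, and also the time-dependent Hartree--Fock equation. The time interval does not depend on $N$, and it is arbitrarily long if the field is weak enough. We also construct the limiting solution, whose density and velocities are unbounded at the nuclei. The proof bootstraps occupation numbers weighted by their energy distance from the moving Fermi surface, first pointwise in position and then globally.
\end{abstract}

\section{Introduction and Main Result}

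Fix distinct points $R_1,\dots,R_{k_0}\in\R^3$ and numbers $Z_k>0$ with $\sum_kZ_k=1$. A system of $N$ electrons, with wave function in $\bigwedge^NL^2(\R^3;\mathbb C^2)$, evolves by $i\hbar\partial_t\Psi_{N,t}=H_N(t)\Psi_{N,t}$, where $\hbar=N^{-1/3}$ and
\begin{equation}
H_N(t):=\sum_{j=1}^N\Big(-\frac{\hbar^2}2\Delta_{x_j}+\Vn(x_j)+U_t(x_j)\Big)+\frac1N\sum_{i<j}V(x_i-x_j)\;.
\end{equation}
Here $V(x):=|x|^{-1}$ and $\Vn:=-\sum_kZ_kV(\cdot-R_k)$. The driving potential $U\in C^2_c([0,T]\times\R^3)$ is real and satisfies $U_0=0$. This scaling is only a choice of units. The operator $N^{4/3}H_N$ is the usual Hamiltonian of a neutral molecule with nuclear charges $NZ_k$, with lengths measured in units of $N^{-1/3}$ and times in units of $N^{-1}$.

The static problem is well understood. For a density $g(x,p)$ on phase space, put $\rho_g:=\int g\di p$ and
\[
\cE_t(g):=\int\Big(\frac{|p|^2}2+\Vn+U_t\Big)g+D(\rho_g)\;,\qquad D(\sigma):=\frac12\int\sigma\,(V*\sigma)\;.
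\]
Let $E_{\rm gs}:=\inf\operatorname{spec}H_N(0)$ and $c_0:=2(2\pi)^{-3}$. By the theorem of Lieb and Simon \cite{LS77,Lie81}, $E_{\rm gs}/N$ converges to the minimum of $\cE_0$ over probability densities $g\le c_0$. The minimizer is the Thomas--Fermi state
\begin{equation}\label{eq:TF}
f_0=c_0\one_{\{h_0<0\}}\;,\qquad h_0:=\frac{|p|^2}2+\Phi_0(x)\;,\qquad\Phi_0:=\Vn+V*\rho_0\;,\quad\rho_0:=\rho_{f_0}\;.
\end{equation}
Moreover $\Phi_0<0$ everywhere, and $\Phi_0=O(|x|^{-4})$ at infinity.

Our subject is the motion out of this state. It is expected to obey
\begin{equation}\label{eq:VP}
\cD_tf=0\;,\qquad\cD_t:=\partial_t+p\cdot\nabla_x-\nabla(\Vn+U_t+V*\rho_t)\cdot\nabla_p\;,\qquad\rho_t:=\rho_{f_t}\;.
\end{equation}

\paragraph{The Dynamics of Large Coulomb Systems in Context}
Time-dependent versions of Thomas--Fermi theory go back to Bloch \cite{Blo33}. For regular potentials, the Vlasov equation was derived from the many-fermion dynamics in \cite{NS81,Spo81} (see \cite{CS26} for magnetic fields), and the Hartree--Fock equation in \cite{EESY04,BPS14}. Chong, Lafleche and Saffirio \cite{CLS24} treat mixed states and pair potentials $|x|^{-a}$ with $a<1/2$. For $a=1$ they need times of order $\hbar^{1/2}$ or an $N$-dependent cutoff, and a cutoff is also used in \cite{CLL22}.

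The closest work is that of Porta, Rademacher, Saffirio and Schlein \cite{PRSS17}, whose stated motivation is the dynamics of large atoms and molecules. They derive the Hartree--Fock equation with Coulomb interaction under an assumption on its solution. They verify this assumption only for translation invariant states, and they note that it may be harder to justify in the presence of a nucleus. We know of no unconditional derivation of the nonlinear dynamics that admits point nuclei.

The nuclei already cause a problem for \eqref{eq:VP} itself. The state \eqref{eq:TF} has $\rho_0\notin L^2$ and an infinite third velocity moment, and its particles collide with the nuclei. Uniqueness theory for Vlasov--Poisson rests on bounded densities or high moments \cite{LP91,Loe06}, and rough solutions need not be unique \cite{Non26}. For repulsive point charges there is a global theory \cite{MMP11}. For attractive ones, \cite{CMMP12,CZW15} prove existence, in two dimensions and for weak solutions in three, respectively.

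\subsection{Main Result}

Let $d(x):=\min\{1,\min_k|x-R_k|\}$. We describe a solution by a function $e_t$ that measures the signed energy distance from its Fermi surface.

\begin{definition}\label{def:reg}
A \emph{regular solution} on $[0,T]$ is a family of probability densities $f_t=c_0\one_{\Omega_t}$ with $\Omega_t=\{e_t<0\}$ and
\[
e_t=h_t+b_t\;,\qquad h_t=h_0+W_t\;,\qquad W_t=U_t+V*(\rho_t-\rho_0)\;,
\]
such that $W_0=0$, $b_0=0$, and for some constant $C$:
\begin{enumerate}
\item[(a)] $W$ is bounded and Lipschitz in $(t,x)$. The function $b$ is locally Lipschitz away from the nuclei, vanishes for $|h_t|\ge C$, and satisfies $|b|+|\partial_tb|+d^{1/2}|\nabla_pb|\le C$.
\item[(b)] $|\cD_te|\le C\min\{1,|e|\}$ almost everywhere.
\item[(c)] $|\{p:|e_t(x,p)|\le s\}|\le Cs\,(d(x)^{-1/2}+s^{1/2})$ for all $t$, $x$ and $s>0$.
\end{enumerate}
\end{definition}

Approximating the step function and using (b) and (c), one sees that $f$ solves \eqref{eq:VP} in the sense of distributions away from the nuclei. By Scheff\'e's lemma, $t\mapsto f_t$ is continuous in $L^1$.

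Fix a real even function $G$ with $\|G\|_2=1$ and $\hat G\in C_c^\infty(\R^3)$. With $r:=\hbar^{1/2}$ and $z=(x,p)$, set
\[
G_z(y):=r^{-3/2}G\Big(\frac{y-x}r\Big)e^{ip\cdot y/\hbar}\;,\qquad\Op(a):=(2\pi\hbar)^{-3}\int a(z)\,|G_z\rangle\langle G_z|\di z\;.
\]
These operators act trivially on the spin, and $\Op(1)=1$. The Husimi function of $\Psi_{N,t}$ is the probability density $(2\pi\hbar)^{-3N}|\langle G_{z_1}\otimes\dots\otimes G_{z_N},\Psi_{N,t}\rangle|^2$, summed over spins. We write $m^{(k)}_{N,t}$ for its marginals and $\gamma_{N,t}$ for the one-particle density matrix, with $\tr\gamma_{N,t}=N$.

\begin{theorem}[Main result]\label{thm:main}
For every $A\ge1$ there is $\delta>0$, depending only on $A$ and the nuclei, with the following property. If
\begin{equation}\label{eq:small}
T\le A\;,\qquad\|U\|_{C^2}\le A\;,\qquad T\,\|U\|_{C^2}\le\delta\;,
\end{equation}
then there is exactly one regular solution $f$ on $[0,T]$. Let $\Psi_{N,0}\in H^2$ be normalized, with
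\begin{equation}\label{eq:init}
\langle\Psi_{N,0},H_N(0)\Psi_{N,0}\rangle\le E_{\rm gs}+o(N)\;.
\end{equation}
Then, as $N\to\infty$ and uniformly in $t\in[0,T]$:
\begin{itemize}
\item for every fixed $k$,
\begin{equation}\label{eq:main}
\begin{gathered}
N^{-1}\tr\big|\gamma_{N,t}-\Op(\one_{\Omega_t})\big|\to0\;,\qquad\|m^{(k)}_{N,t}-f_t^{\otimes k}\|_{L^1}\to0\;,\\
N^{-1}\langle\Psi_{N,t},H_N(t)\Psi_{N,t}\rangle\to\cE_t(f_t)\;;
\end{gathered}
\end{equation}
\item if $\omega_{N,t}$ is the density matrix of an $H^2$ solution of the time-dependent Hartree--Fock equation for $H_N(t)$, whose initial Slater determinant satisfies \eqref{eq:init}, then $N^{-1}\tr|\gamma_{N,t}-\omega_{N,t}|\to0$.
\end{itemize}
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item The exact ground state and the Hartree--Fock ground state satisfy \eqref{eq:init}. No commutator bounds are assumed at any time. For the Hartree--Fock Cauchy problem see \cite{CL99}.

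\item Condition \eqref{eq:small} covers every field for a short time, and every time for a weak field. In both cases the thresholds are independent of $N$. Unless $U=0$ the solution is not stationary, so a positive fraction of the electrons is excited. By \eqref{eq:main}, the position and momentum distributions converge in $L^1$ to the marginals of $f_t$.

\item We obtain no rate, and we do not treat ions. For strong fields and long times we prove only that convergence lasts as long as the solution stays regular.

\item The structure of our estimates resembles that in the work of Benedikter, Lill and Naidu \cite{BLN25} on the momentum distribution in the random phase approximation, which builds on \cite{BL25}. Starting from $0\le a_q^*a_q\le1$, they bound the errors in a Duhamel formula for occupation numbers by the occupation numbers themselves. They keep a local quantity, weighted by the energy distance from the Fermi surface, at the distinguished momentum, and use a global one elsewhere. We do the same for a Fermi surface that depends on $x$ and $t$, but without bosonization. The local estimate is what absorbs the singularity at the nuclei.

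Our global quantity is a modulated energy in the sense of \cite{Bre00}. Its coercivity is a classical counterpart of the inequality of \cite{FLLS13}. Section~\ref{sec:limit} follows ideas of \cite{Spo81,FLS18}. The regularization of collisions \cite{KS65} was used for one quantum particle in \cite{GK91}.
\end{enumerate}
\end{remarks}

The theorem splits into a statement about \eqref{eq:VP} and a statement about the many-body system. The second needs no smallness. A subscript $1$ on an operator means that it acts on the first particle.

\begin{proposition}[Moving Fermi surface]\label{prop:exist}
For every $A\ge1$ there is $\delta>0$ such that \eqref{eq:small} implies the existence of a regular solution on $[0,T]$.
\end{proposition}

\begin{proposition}[Convergence]\label{prop:conv}
Let $T$ and $U$ be arbitrary, and let $f$ be a regular solution on $[0,T]$. Let $t\mapsto\Psi_{N,t}\in H^2$ be continuous families of normalized antisymmetric functions satisfying \eqref{eq:init}. Assume that their expectation values obey
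\begin{equation}\label{eq:Ehr}
\frac{\mathrm d}{\mathrm dt}\langle H_N(t)\rangle=N\langle\partial_tU_t(x_1)\rangle\;,\qquad\frac{\mathrm d}{\mathrm dt}\langle O_1\rangle=\frac i\hbar\langle[H_N(t),O_1]\rangle
\end{equation}
for every bounded one-particle operator $O$. Then \eqref{eq:main} holds uniformly in $t$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Schr\"odinger evolution satisfies \eqref{eq:Ehr}. So does the Slater determinant of a Hartree--Fock solution: the first identity is its energy balance, and the second is the Hartree--Fock equation, by Wick's rule. Hence \eqref{eq:main} holds for both, with the solution from Proposition~\ref{prop:exist}, and the last claim follows from the triangle inequality. Two regular solutions are limits of the same sequence, so they coincide.
\end{proof}

Section~\ref{sec:constr} proves Proposition~\ref{prop:exist}. Section~\ref{sec:duhamel} derives a Duhamel formula for the occupation of phase space, and Section~\ref{sec:limit} passes to the limit in it. Section~\ref{sec:errors} bounds the error term, and Section~\ref{sec:concl} closes the bootstrap.

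\section{Fermi Surface Construction}\label{sec:constr}

\subsection{Preliminary Bounds}

Let $K:=-\nabla V$. Choose a smooth nonincreasing function $\theta$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and split
\[
V=V_\ell+V^\ell\;,\qquad V_\ell(x):=\theta(|x|/\ell)V(x)\;,\qquad K^\ell:=-\nabla V^\ell\;.
\]
For $0<\ell\le d(x)/2$ this splitting gives
\begin{equation}\label{eq:pot}
|\nabla^2(V*\sigma)(x)|\le C\ell\sup_{B(x,\ell)}|\nabla\sigma|+C\int_{|x-y|\ge\ell/2}\frac{|\sigma(y)|}{|x-y|^3}\di y\;.
\end{equation}

Put $\pF:=(-2\Phi_0)^{1/2}$ and $\beta(x):=d(x)^{-1/2}(1+|x|)^{-2}$. Then $0<\pF\le C\beta$, and $\rho_0$ is a multiple of $\pF^3$. Hence $V*\rho_0$ is bounded, $|\nabla V*\rho_0|\le Cd^{-1/2}$, and $|\nabla\rho_0|\le C\beta d^{-2}$. By \eqref{eq:pot}, $|\nabla^2V*\rho_0|\le Cd^{-3/2}$, and $\nabla^2\Phi_0\to0$ at infinity. Taylor's formula for the positive function $-\Phi_0$ gives
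\[
|\nabla\pF(x)|^2\le\max\Big\{2|\Phi_0(x)|,\ \sup_{B(x,1)}|\nabla^2\Phi_0|\Big\}\;,
\]
so $\nabla\pF\to0$ at infinity as well.

Directly from \eqref{eq:TF},
\begin{equation}\label{eq:window}
|\{p:|h_0|\le s\}|\le Cs(d^{-1/2}+s^{1/2})\;,\qquad|p|\le C(d^{-1/2}+|h_0|^{1/2})\;.
\end{equation}
Let $\theta_n(x)$ be standard cutoffs that vanish if $d\le1/n$ or $|x|\ge2n$, and equal $1$ if $d\ge2/n$ and $|x|\le n$. If $0\le g\le C$ and $\int g\le C$, then \eqref{eq:window} implies
\begin{equation}\label{eq:flux}
\int_{\{|h_0|\le C\}}|p|\,|\nabla\theta_n|\,g\le C'/n\;.
\end{equation}

Suppose now that $0\le f_t\le c_0$ has bounded mass, solves a Vlasov equation away from the nuclei, and equals $f_0$ for $|h_0|\ge C$. Its current $j:=\int pf\di p=\int p(f-f_0)\di p$ satisfies $|j|\le Cd^{-1}$ and is bounded in $L^1$. Testing the equation with $\theta_n$ times a function of $(t,x)$ and using \eqref{eq:flux}, we find that the mass is conserved and
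\begin{equation}\label{eq:cont}
\partial_t\rho+\operatorname{div}j=0\quad\text{on all of }\R^3\;.
\end{equation}

\subsection{Transport in a Given Potential}

Assume \eqref{eq:small}. Set $\eta:=\|U\|_{C^2}$ and $M(t):=2\eta e^{\Lambda t}$. Let $\cK$ be the set of continuous functions $W$ on $[0,T]\times\R^3$ with $W_0=0$ and, almost everywhere,
\begin{equation}\label{eq:K}
|W|\le\tfrac14\;,\quad|\partial_tW|\le M_0\;,\quad|\nabla\partial_tW|\le M(t)\;,\quad|\nabla^2W|\le\big(\eta+(4A)^{-2}\big)d^{-1}\;.
\end{equation}
This set is convex and compact for locally uniform convergence.

We choose $M_0$ and $\Lambda\ge1$ later, and $\delta$ last. In this section, constants $c,C$ depend only on $A$ and the nuclei, and $o_\delta(1)$ tends to zero with $\delta$ at fixed $\Lambda$. By \eqref{eq:small}, $T^{2/3}M(T)=o_\delta(1)$, and thus $|\nabla W|=o_\delta(1)$. Also $M(T)\le6A$ for small $\delta$. This is clear if $T\le1/\Lambda$, and otherwise $\eta\le\delta\Lambda$.

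Let $\cW:=\{(t,x,p):0\le t\le T,\ d(x)>0,\ |h_0(x,p)|<3\}$.

\begin{lemma}[Energy shift]\label{lem:shift}
Let $W\in\cK$ and let $\delta$ be small. There is a locally Lipschitz function $\chi$ on $\cW$, vanishing at $t=0$, such that $\psi:=h_0+\chi$ is constant along the trajectories of $h_0+W$. It satisfies $|\chi|=o_\delta(1)$ and
\begin{equation}\label{eq:shift}
|\partial_t\chi|+\frac{|\nabla_p\chi|}{1+|p|}+d^2|\nabla_x\chi|\le\varepsilon(t):=CM(t)\min\{T,\Lambda^{-1}\}^{2/3}\;.
\end{equation}
At each point of $\cW$, the value of $\chi$ depends continuously on $W\in\cK$.
\end{lemma}

\begin{proof}
\emph{Regularization.} Extend $W$ by zero to $t<0$. Fix a small $r_0>0$ and introduce a new time $\tau$ by $\mathrm dt/\mathrm d\tau=\min\{d(x),r_0\}$. We consider trajectories as long as $|h_0|\le4$. In the region $d\ge r_0/4$, the equations for $(x,p,t)$ in the time $\tau$ have a bounded Lipschitz right-hand side.

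In the ball $B(R_k,r_0)$, move $R_k$ to the origin and write $\Phi_0=-Z_k/|x|+\reg$. We use the Kustaanheimo--Stiefel transformation \cite{KS65,SS71}. For $u\in\R^4$ let
\[
L(u):=\begin{pmatrix}u_1&-u_2&-u_3&u_4\\u_2&u_1&-u_4&-u_3\\u_3&u_4&u_1&u_2\end{pmatrix},\qquad x=L(u)u\;,\qquad v=\tfrac12L(u)^{\mathsf T}p\;.
\]
Then $|x|=|u|^2$ and $p=2L(u)v/|u|^2$. With $H=h_0(x,p)$ and primes denoting $\tau$-derivatives, Newton's equations become
\begin{equation}\label{eq:KS}
\begin{aligned}
u'&=v\;,&v'&=\tfrac12(H-\reg)u-\tfrac12|u|^2L(u)^{\mathsf T}\nabla(\reg+W)\;,\\
t'&=|u|^2\;,&H'&=-2v\cdot L(u)^{\mathsf T}\nabla W\;.
\end{aligned}
\end{equation}
The projected solution does not depend on which $u$ above $x$ is chosen initially. The relation $2|v|^2=Z_k+(H-\reg)|u|^2$ is preserved, so $v$ is bounded and the zeros of $u$ are isolated.

The right-hand side of \eqref{eq:KS} is bounded and Lipschitz in $(u,v,H,t)$, including at $u=0$. Indeed, its first derivatives are controlled by
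\[
1+|\reg|+|x||\nabla\reg|+|x|^2|\nabla^2\reg|+|\nabla W|+|x||\nabla^2W|+|\nabla\partial_tW|\le C\;.
\]
We use \eqref{eq:KS} to continue trajectories through collisions.

\emph{Time spent near a nucleus.} If $r_0$ is small, \eqref{eq:KS} gives
\[
|x|''=Z_k+2(H-\reg)|x|-|x|\,x\cdot\nabla(\reg+W)\ge Z_k/2\;.
\]
So during a $\tau$-interval of length $S$ spent in the ball, $t$ increases by at least $Z_kS^3/48$. Since $|x'|\le C$, on a $\tau$-interval of length at most $c$ a trajectory either stays in one ball or stays in $d\ge r_0/2$. Write $(X(s),P(s))$ for the trajectory at physical time $s$. For every time interval $I$ with $|I|\le A+1$, we conclude that
\begin{equation}\label{eq:time}
\int_I\frac{\mathrm ds}{\min\{d(X(s)),r_0\}}\le C|I|^{1/3}\;,\qquad\int_I(1+|P(s)|)\di s\le C|I|^{2/3}\;.
\end{equation}
The second bound follows from the first by \eqref{eq:window} and the Cauchy--Schwarz inequality.

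Since $\mathrm dH=-P\cdot\nabla W\di s$, the value of $H$ changes by $o_\delta(1)$ in total. Thus the backward trajectory from $(t,x,p)\in\cW$ keeps $|H|\le4$, and it reaches negative times after a $\tau$-time at most $C$. Let $\psi(t,x,p)$ be the constant value of $H$ at negative times. Then $|\chi|=o_\delta(1)$. Because $H+W$ has time derivative $\partial_sW$ along the trajectory,
\begin{equation}\label{eq:chi}
\chi(t,x,p)=\int_0^t\big[\partial_sW(s,x)-\partial_sW(s,X(s))\big]\di s\;.
\end{equation}
Here $\partial_sW(s,\cdot)$ is Lipschitz with constant $M(s)$ for almost every $s$.

\emph{Dependence on the data.} Take a second point $(\tilde t,\tilde x,\tilde p)$ with $\tilde t\le t$, such that
\[
\Delta:=|t-\tilde t|+(1+|p|)|p-\tilde p|+d(x)^{-2}|x-\tilde x|
\]
is small. In either set of coordinates the two points are at distance at most $C\Delta$. Near a nucleus this is seen by choosing $u$ locally as a smooth function of $x$ with $|\nabla u|\le C|x|^{-1/2}$.

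On the shell $r_0/4\le d\le r_0$ the two sets of coordinates are related by Lipschitz maps. Crossing the shell takes a $\tau$-time at least $c$, so we change coordinates a bounded number of times. By Gr\"onwall's lemma, the positions and physical times of the two trajectories differ by at most $C\Delta$ at equal $\tau$. At equal physical times $0\le s\le\tilde t$ we therefore have
\[
|X(s)-\tilde X(s)|\le C\Delta+\int_{s-C\Delta}^{\min\{s+C\Delta,\tilde t\}}|\tilde P(s')|\di s'\;.
\]
For $s\in[\tilde t,t]$, \eqref{eq:time} gives $|x-X(s)|\le C\Delta^{2/3}$. Inserting both bounds in \eqref{eq:chi},
\[
|\chi-\tilde\chi|\le C\Delta\,e^{C\Lambda\Delta}\int_{-C\Delta}^{\tilde t}M(s)(1+|\tilde P(s)|)\di s+C\Delta^{5/3}\;.
\]
Apply \eqref{eq:time} once to the whole interval, and once to its pieces of length $1/\Lambda$. This bounds the integral by $CM(t)\min\{T+C\Delta,\Lambda^{-1}\}^{2/3}$. Letting $\Delta\to0$ proves \eqref{eq:shift}.

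Finally, if $W^n\to W$ in $\cK$, then $\nabla W^n$ is bounded and converges locally uniformly away from the nuclei. The vector fields then converge locally uniformly in both sets of coordinates, and so $\chi^n\to\chi$ pointwise.
\end{proof}

\begin{lemma}[Density of states]\label{lem:dos}
There is $s_0\in(0,\frac14]$ such that for small $\delta$, all $W\in\cK$ and all $s\le s_0$,
\[
|\{p:(t,x,p)\in\cW,\ |\psi(t,x,p)|\le s\}|\le Cs\,(\beta(x)+s^{1/2})\;.
\]
\end{lemma}

\begin{proof}
Choose $\varrho_0\ge8A$ so large that for $|x|\ge\varrho_0/2$ we have $d=1$, $\Phi_0\ge-1$, $|\nabla^2\Phi_0|\le(4A)^{-2}$ and $|\nabla\pF|\le(8A)^{-1}$.

On $|x|\le\varrho_0$ we have $\pF\ge c$. If $s_0$ and $\delta$ are small, the set in question lies in the shell $|h_0|\le2s_0$, where $|p|$ is comparable to $\pF$. By \eqref{eq:shift}, the radial derivative of $\psi$ in $p$ is at least $|p|/2$ on this shell. So the volume is at most $Cs\pF$.

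Now let $|x|\ge\varrho_0$. The admissible $p$ form a ball, and their backward trajectories stay in $B(x,4A)$. There the force has a Lipschitz constant $\kappa$ with $\kappa T^2\le\frac14$, by \eqref{eq:K} and \eqref{eq:small}. Let $X=X(0)$ and $P=P(0)$. As functions of $p$, $X$ is $2A$-Lipschitz and $P-p$ is $\frac14$-Lipschitz.

We may therefore use $P$ as the variable, at the price of a bounded Jacobian. Then $q(P):=\pF(X)$ is $\frac12$-Lipschitz and at most $C\beta(x)$. Extend it to $\R^3$ with the same bounds. Since
\[
2\psi=(|P|-q(P))(|P|+q(P))\;,
\]
the condition $|\psi|\le s$ forces $|P|\le\varrho:=C\beta(x)+\sqrt{2s}$ and $\big||P|-q(P)\big|\le2s/|P|$. Along each ray, $|P|-q(P)$ has slope at least $\frac12$. The part of the set where $|P|$ is of order $2^{-i}\varrho$ thus has volume at most $Cs2^{-i}\varrho$. Sum over $i\ge0$.
\end{proof}

\subsection{The Self-Consistent Potential}

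\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Given $W\in\cK$, let $f:=c_0\one_{\{\psi<0\}}$ on $\cW$ and $f:=f_0$ elsewhere. Then $f=f_0$ for $|h_0|\ge\frac14$, and $f$ solves the linear Vlasov equation of $h_0+W$ away from the nuclei. Its mass is at most $C$. For $|x|\le\varrho_0$ this follows from \eqref{eq:window}, and for $|x|\ge\varrho_0$ from Liouville's theorem. So the mass equals one and \eqref{eq:cont} holds. Put $\sigma_t:=\rho_t-\rho_0$ and $\cT W:=U+V*\sigma$.

Let $(t,x)$ and $(\tilde t,\tilde x)$ be close. The values of $f$ there can differ only for those $p$ at which $|\psi|$ is at most the change in $\psi$. Lemmas~\ref{lem:shift} and~\ref{lem:dos} therefore give
\[
|\partial_t\sigma|\le C\varepsilon(t)\beta\;,\qquad|\nabla\sigma|\le Cd^{-5/2}\;,\qquad|\sigma|\le\varepsilon_1\beta\quad\text{with }\varepsilon_1=o_\delta(1)\;.
\]
We verify the four conditions in \eqref{eq:K} for $\cT W$.
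\begin{itemize}
\item Since $|K|*\beta$ is bounded, $|\nabla\partial_t\cT W|\le\eta+CM(t)\Lambda^{-2/3}$. We fix $\Lambda$ so large that this is at most $M(t)$.
\item By \eqref{eq:cont}, $|\partial_tV*\sigma|\le V_1*|\partial_t\sigma|+|K^1|*|j|\le C$. We fix $M_0:=A+C$.
\item For every $n\ge1$ we have $|\cT W|\le\delta+C\varepsilon_1n^2+2/n$. This is at most $\frac14$ for $n=16$ and small $\delta$.
\item By \eqref{eq:pot} with $\ell=\varepsilon_1d^2/2$,
\[
|\nabla^2V*\sigma|\le C\varepsilon_1d^{-1/2}\big(1+|\log(\varepsilon_1d)|\big)\le C\varepsilon_1^{1/2}d^{-1}\;.
\]
This is at most $(4A)^{-2}d^{-1}$ for small $\delta$.
\end{itemize}
Thus $\cT$ maps $\cK$ into itself.

If $W^n\to W$ in $\cK$, then $\psi^n\to\psi$ pointwise, and the zero set of $\psi$ in each momentum fibre is null. Hence $\rho^n_t\to\rho_t$ pointwise. These densities have mass one and are bounded by $Cd^{-3/2}$, so $\cT W^n\to\cT W$ pointwise, and then in $\cK$ by compactness. The Schauder--Tychonoff theorem provides a fixed point $W$.

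Take $\zeta\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and define
\[
h:=h_0+W\;,\qquad b:=\zeta(h)(\chi-W)\;,\qquad e:=h+b\;.
\]
We have $e=\psi$ for $|h|\le1$, and $|e|\ge\frac12$ with the sign of $h$ elsewhere. So $f=c_0\one_{\{e<0\}}$. Property (a) follows from \eqref{eq:shift} and \eqref{eq:window}. Since $\cD_th=\partial_tW$ and $\cD_t\psi=0$,
\[
\cD_te=\big(1-\zeta(h)+\zeta'(h)(\chi-W)\big)\partial_tW\;.
\]
This is bounded and vanishes for $|h|\le1$, which proves (b). Property (c) follows from Lemma~\ref{lem:dos} for $s\le s_0$, and from \eqref{eq:window} for $s>s_0$.
\end{proof}

\section{Duhamel Formula}\label{sec:duhamel}

From now on we work under the assumptions of Proposition~\ref{prop:conv}. Constants may depend on $T$, $U$ and $f$, but not on $N$. We abbreviate $m_{N,t}:=m^{(1)}_{N,t}$ and $E_N(t):=\langle H_N(t)\rangle/N$.

By \eqref{eq:Ehr}, $E_N$ is uniformly Lipschitz. The Lieb--Thirring inequality \cite{LT75} then bounds the kinetic energy per particle, as well as the $L^{5/3}$ norm of the probability density of $x_1$. In particular,
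\begin{equation}\label{eq:kin}
\int|p|^2m_{N,t}=\langle-\hbar^2\Delta_{x_1}\rangle+O(\hbar)\le C\;.
\end{equation}

Up to the factor $(2\pi\hbar)^{-3k}(N-k)!/N!$, the marginal $m^{(k)}_{N,t}$ is a sum of $2^k$ terms. Each term is the squared norm of a product of $k$ annihilation operators applied to $\Psi_{N,t}$. These operators have norm one, so
\begin{equation}\label{eq:Pauli}
m^{(k)}_{N,t}\le c_0^k\,N^k(N-k)!/N!\;.
\end{equation}
This is the starting point of the bootstrap.

Let $a$ be real, smooth and compactly supported. With $\xi=(y-y')/\hbar$, the kernel of $\Op(a)$ is
\begin{equation}\label{eq:kernel}
\hbar^{-3}\int G_{(x,0)}(y)\,G_{(x,0)}(y')\,\check a(x,\xi)\di x\;,\qquad\check a(x,\xi):=(2\pi)^{-3}\int a(x,p)e^{ip\cdot\xi}\di p\;.
\end{equation}

\begin{lemma}[Short distances]\label{lem:short}
For $0<\ell\le1$ and $y_0\in\R^3$,
\[
\tr\big|[V_\ell(\cdot-y_0),\Op(a)]\big|\le C_aN\hbar\,\ell^{1/2}\;.
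\]
\end{lemma}

\begin{proof}
Since $\hat G$ has compact support, $\Op(a)=\Op(a)\Pi$ for a smooth compactly supported function $\Pi$ of $-i\hbar\nabla$. Let $B$ be either $\Op(a)$ or $\Pi$. In both cases $|B(y,y')|\le C_a\hbar^{-3}(1+|\xi|)^{-5}$. Only this translation invariant bound will be used, so we may take $y_0=0$.

Let $w(y):=(\hbar+|y|)(1+|y|)$. As $\|w^{-1}\|_2\le C$, both $w^{-1}B$ and $Bw^{-1}$ have Hilbert--Schmidt norm at most $C_a\hbar^{-3/2}$. With $y_*:=\min\{|y|,|y'|\}$ we have
\[
|V_\ell(y)-V_\ell(y')|\le C\big||y|^{-1}-|y'|^{-1}\big|\,\one_{\{y_*\le\ell\}}\;.
\]
It follows that
\[
\big(w(y)+w(y')\big)|V_\ell(y)-V_\ell(y')|\le C\hbar\,(1+|\xi|)^2\,y_*^{-1}\,\one_{\{y_*\le\ell\}}\;.
\]
Hence $[V_\ell,B]w$ and $w[V_\ell,B]$ have Hilbert--Schmidt norm at most $C_a(\ell/\hbar)^{1/2}$. The claim follows from $\hbar^{-2}=N\hbar$ and
\[
[V_\ell,\Op(a)]=\big([V_\ell,\Op(a)]w\big)\big(w^{-1}\Pi\big)+\big(\Op(a)w^{-1}\big)\big(w[V_\ell,\Pi]\big)\;.\qedhere
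\]
\end{proof}

\begin{proposition}[Duhamel formula]\label{prop:duhamel}
Let $a\in C_c^\infty([0,T]\times\R^6)$ and $0<\ell\le1$. Put $\Vn^\ell:=-\sum_kZ_kV^\ell(\cdot-R_k)$. Then
\begin{align*}
\int a_tm_{N,t}-\int a_0m_{N,0}=\int_0^t\Big[&\int\big(\partial_sa+p\cdot\nabla_xa-\nabla(\Vn^\ell+U_s)\cdot\nabla_pa\big)m_{N,s}\\
&+\int K^\ell(x_1-x_2)\cdot\nabla_pa_s(z_1)\,m^{(2)}_{N,s}+\mathrm{err}_s\Big]\di s\;,
\end{align*}
with $|\mathrm{err}_s|\le C_a\ell^{1/2}+C_{a,\ell}\,r$.
\end{proposition}

\begin{proof}
We have $\int a\,m_{N,t}=\langle\Op(a)_1\rangle$, so we evaluate the commutator in \eqref{eq:Ehr}.

\emph{Kinetic energy.} From $-i\hbar\nabla_yG_z=(p+i\hbar\nabla_x)G_z$ and an integration by parts in $x$,
\[
\frac i\hbar\Big[-\frac{\hbar^2}2\Delta,\Op(a)\Big]=\Op(p\cdot\nabla_xa)+\frac{i\hbar}2\int\nabla_xa\cdot\big(|\nabla_xG_z\rangle\langle G_z|-\mathrm{h.c.}\big)\frac{\mathrm dz}{(2\pi\hbar)^3}\;.
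\]
By the Cauchy--Schwarz inequality and the resolution of the identity, the last term has norm at most $C_a\hbar/r=C_ar$.

\emph{Regular potentials.} Let $v$ have bounded first and second derivatives. In \eqref{eq:kernel} we use
\[
\hbar^{-1}\big(v(y)-v(y')\big)=\nabla v(x)\cdot\xi+O\big(|\xi|(|y-x|+|y'-x|)\big)\;.
\]
The Schur test gives $\frac i\hbar[v,\Op(a)]=-\Op(\nabla v\cdot\nabla_pa)+O(r)$ in norm. We apply this to $U_s$, to $\Vn^\ell$, and to $V^\ell(\cdot-y_2)$, where $y_2$ is the position of the second particle. Passing from $y_2$ to the Husimi variable $x_2$ averages $K^\ell$ on the scale $r$, which costs $C_{a,\ell}\,r$. So does replacing the factor $(N-1)/N$ by one.

\emph{Singular parts.} Since $\gamma_{N,s}\le1$, Lemma~\ref{lem:short} bounds the remaining nuclear terms by $C_a\ell^{1/2}$. For fixed position and spin of the second particle, $\Psi_{N,s}$ is antisymmetric in the other $N-1$ particles. The same argument therefore gives
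\[
\hbar^{-1}\big|\langle[V_\ell(y_1-y_2),\Op(a)_1]\rangle\big|\le\frac1{\hbar(N-1)}\sup_{y_0}\tr\big|[V_\ell(\cdot-y_0),\Op(a)]\big|\le C_a\ell^{1/2}\;.\qedhere
\]
\end{proof}

\section{Analysis of the Limit}\label{sec:limit}

Let $\cA$ be the set of functions $g$ on $\R^6$ with $0\le g\le c_0$, $\int g\le1$ and $\int|p|^2g<\infty$. For such $g$ we have $\rho_g\in L^1\cap L^{5/3}$, so $\cE_t(g)$ is finite.

\begin{lemma}[Limit points]\label{lem:limit}
Every subsequence has a further subsequence along which $E_N\to E$ and $\int a\,m_{N,t}\to\int a\,m_t$ uniformly in $t$, for all $a\in C_c^\infty(\R^6)$. The limits satisfy
\begin{equation}\label{eq:E}
E(t)=\cE_0(f_0)+\int_0^t\!\!\int\partial_sU_s\,m_s\di s\;.
\end{equation}
There are probability measures $\bP_t$ on $\cA$, measurable in $t$, whose expectations satisfy
\begin{equation}\label{eq:lsc}
\bE_tg=m_t\;,\qquad\bE_t\,\cE_t(g)\le E(t)\qquad\text{for almost every }t\;.
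\end{equation}
For every Lipschitz function $a$ with compact support in $[0,T]\times\{d>0\}\times\R^3$,
\begin{equation}\label{eq:weak}
\int a_tm_t-\int a_0m_0=\int_0^t\bE_s\int\big(\cD_sa+K*(\rho_g-\rho_s)\cdot\nabla_pa\big)g\di s\;.
\end{equation}
\end{lemma}

\begin{proof}
Proposition~\ref{prop:duhamel} with $\ell=1$ gives equicontinuity in $t$, so the limits exist by the Arzel\`a--Ascoli theorem. By \eqref{eq:kin}, no mass escapes to infinite momentum. Test functions therefore only need to decay in $x$, which we use throughout. Equation \eqref{eq:E} then follows from \eqref{eq:Ehr}, \eqref{eq:init} and the Lieb--Simon theorem.

Let $\bP_{N,t}$ be the law of $\mu:=N^{-1}\sum_j\delta_{z_j}$ under the Husimi function. It lives on the measures of mass at most one, a compact metrizable space for the vague topology. Along a subsequence, $\bP_{N,t}(\mathrm d\mu)\di t$ converges weakly to a measure that disintegrates as $\bP_t(\mathrm d\mu)\di t$. The statements below for almost every $t$ are obtained by integrating against nonnegative continuous functions of $t$.

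For $0\le\phi\in C_c(\R^6)$, the bound \eqref{eq:Pauli} implies
\[
\bE_t\Big(\int\phi\di\mu\Big)^k\le\Big(c_0\int\phi\Big)^k\qquad\text{for every }k\;.
\]
Let $k\to\infty$ and use countably many $\phi$. We see that $\bP_t$-almost every $\mu$ has a density $g\le c_0$. Also $\bE_tg=m_t$, and \eqref{eq:kin} shows that $g\in\cA$ almost surely.

For the energy, we bound $V$ below by $V^\ell$ in the repulsion. We replace $\Vn$ by $\Vn^\ell\ge\Vn$ at a cost $C\|V_\ell\|_{5/2}\le C\ell^{1/5}$. The resulting potentials are Lipschitz, so their expectation values agree with their Husimi averages up to $C_\ell r$. The one-body potential terms converge. The kinetic energy and $\iint V^\ell(x-x')\di\mu\di\mu$ are nonnegative and lower semicontinuous. Letting $N\to\infty$ and then $\ell\to0$ gives \eqref{eq:lsc}.

Now let $a$ be smooth and compactly supported away from the nuclei. In Proposition~\ref{prop:duhamel}, the two-particle term converges to $\bE_s\int(K^\ell*\rho_g)\cdot\nabla_pa\;g$. Since $g\le c_0$, replacing $K^\ell$ by $K$ costs at most $C_a\|K-K^\ell\|_1\le C_a\ell$. On the support of $a$ we have $\Vn^\ell=\Vn$ for small $\ell$. Letting $\ell\to0$ proves \eqref{eq:weak} for smooth $a$.

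Finally, $gK*\rho_g$ is bounded in $L^1_{\rm loc}$ uniformly on $\cA$. So mollification and dominated convergence extend \eqref{eq:weak} to Lipschitz $a$.
\end{proof}

\section{Local and Global Error Estimates}\label{sec:errors}

Fix $t$ and $g\in\cA$, and put $\nu:=g-f_t$. Because $0\le g\le c_0$, the difference $\nu$ has the same sign as $e_t$. Particles outside the Fermi sea and holes inside it thus both count positively in
\[
\epsilon(x):=\int\nu\,e_t\di p=\int|\nu|\,|e_t|\di p\;,\qquad Q_t(g):=\int\epsilon+D(\rho_\nu)\;.
\]
These are our local and global quantities. Expanding $D$ around $\rho_t$ gives
\begin{equation}\label{eq:Q}
Q_t(g)=\cE_t(g)-\cE_t(f_t)+\int b_t\,\nu\;,\qquad\|K*\rho_\nu\|_2^2=8\pi D(\rho_\nu)\;.
\end{equation}
The error term in the bootstrap will couple the field $K*\rho_\nu$ to $J:=\int\nu\,\nabla_pb_t\di p$.

\begin{lemma}[Local estimate]\label{lem:local}
Almost everywhere in $x$,
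\[
|\rho_\nu|\le C\big(d^{-1/4}\epsilon^{1/2}+\epsilon^{3/5}\big)\;,\qquad|J|\le C\min\{d^{-3/4}\epsilon^{1/2},\,d^{-1}\}\;.
\]
\end{lemma}

\begin{proof}
For $s>0$, use $|\nu|\le c_0$ where $|e_t|\le s$, and $|\nu|\le|\nu||e_t|/s$ elsewhere. By property (c),
\[
\int|\nu|\di p\le Csd^{-1/2}+Cs^{3/2}+\epsilon/s\;.
\]
The choice $s=\min\{d^{1/4}\epsilon^{1/2},\epsilon^{2/5}\}$ gives the first bound.

On the support of $b_t$ we have $|e_t|\le C$. If we integrate only over this support, the term $s^{3/2}$ can be dropped, and the integral is also at most $Cd^{-1/2}$. Take $s=d^{1/4}\epsilon^{1/2}$ and multiply by $|\nabla_pb_t|\le Cd^{-1/2}$.
\end{proof}

\begin{lemma}[Global estimate]\label{lem:global}
Uniformly in $t$ and $g\in\cA$,
\[
\Big|\int\nu\,\cD_te\Big|+\Big|\int J\cdot K*\rho_\nu\Big|\le CQ_t(g)\;.
\]
\end{lemma}

\begin{proof}
Write $Q=Q_t(g)$. The first term is at most $C\int\epsilon$ by property (b). Let $\mathcal N:=\{d<1\}$, a bounded set. Outside $\mathcal N$ we have $|J|\le C\epsilon^{1/2}$, so this region contributes at most $CQ$ by \eqref{eq:Q} and the Cauchy--Schwarz inequality.

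On $\mathcal N$ we use
\[
|\rho_\nu|\le C\big(\epsilon^{1/2}+\epsilon^{3/5}+\one_{\mathcal N}d^{-1/4}\epsilon^{1/2}\big)
\]
and treat the three terms in turn.

The Hardy--Littlewood--Sobolev inequality gives $\||K|*\epsilon^{1/2}\|_6\le CQ^{1/2}$. On the other hand,
\[
\|J\|_{L^{6/5}(\mathcal N)}\le C\|d^{-3/4}\|_{L^3(\mathcal N)}\,Q^{1/2}\le CQ^{1/2}\;.
\]

Likewise $\||K|*\epsilon^{3/5}\|_{15/4}\le CQ^{3/5}$. Interpolating the two bounds on $J$ gives $|J|\le Cd^{-4/5}\epsilon^{2/5}$, and so
\[
\|J\|_{L^{15/11}(\mathcal N)}\le C\|d^{-4/5}\|_{L^3(\mathcal N)}\,Q^{2/5}\le CQ^{2/5}\;.
\]

The third term is scale critical. We have $\one_{\mathcal N}d^{-1/4}\in L^{12,\infty}$, $K\in L^{3/2,\infty}$ and $\one_{\mathcal N}d^{-3/4}\in L^{4,\infty}$. By the H\"older and Young inequalities in Lorentz spaces \cite{ONe63}, multiplication, convolution and multiplication by these three functions map
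\[
L^2\to L^{12/7,2}\to L^{4,2}\to L^2\;.
\]
Therefore
\[
\int_{\mathcal N}d^{-3/4}\epsilon^{1/2}\;|K|*\big(\one_{\mathcal N}d^{-1/4}\epsilon^{1/2}\big)\le C\|\epsilon^{1/2}\|_2^2\le CQ\;.\qedhere
\]
\end{proof}

\section{Conclusion of the Proof of Proposition~\ref{prop:conv}}\label{sec:concl}

\begin{proof}[Proof of Proposition~\ref{prop:conv}]
Take a subsequence as in Lemma~\ref{lem:limit}, and define
\[
\Xi(t):=E(t)-\cE_t(f_t)+\int b_t\,(m_t-f_t)\;.
\]
Then $\Xi$ is bounded and $\Xi(0)=0$. By \eqref{eq:lsc} and \eqref{eq:Q},
\begin{equation}\label{eq:coercive}
0\le\bE_tQ_t(g)\le\Xi(t)\qquad\text{for almost every }t\;.
\end{equation}

\paragraph{Evolution of the limit point:}
Apply \eqref{eq:weak} to $a=b\,\theta_n$ and let $n\to\infty$. The term containing $\nabla\theta_n$ vanishes by \eqref{eq:flux}. The function $\cD_sb=\cD_se-\partial_sW$ is bounded. By \eqref{eq:window}, $\int g|\nabla_pb|\di p$ is bounded in $L^2(\R^3)$ uniformly on $\cA$, and $\bE_s\|K*\rho_\nu\|_2^2\le C$ by \eqref{eq:coercive}. Dominated convergence gives
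\begin{equation}\label{eq:bm}
\int b_tm_t=\int_0^t\bE_s\int\big(\cD_sb+K*\rho_\nu\cdot\nabla_pb\big)g\di s\;.
\end{equation}

\paragraph{Evolution of the regular solution:}
Let $\varphi_t:=V*\rho_t$ and $e_-:=\max\{-e,0\}$. We have
\[
\cE_t(f_t)+\int b_tf_t=-c_0\int(e_t)_--D(\rho_t)\;.
\]
Both $\partial_te$ and $\partial_t\varphi$ are bounded, and $\rho_t$ is continuous in $L^1$. So the right-hand side is Lipschitz in $t$, with derivative
\[
\int f\,\partial_te-\int\rho_t\,\partial_t\varphi=\int(\partial_tU+\partial_tb)f\;.
\]
Here $\partial_tb$ may be replaced by $\cD_tb$. Indeed, $(\cD_t-\partial_t)b=(\cD_t-\partial_t)e$ is bounded, and an integration by parts gives
\[
\int\theta_nf\,(\cD_t-\partial_t)e=c_0\int e_-\,p\cdot\nabla\theta_n\;.
\]
Near the nuclei, $e_-$ differs from the function $\max\{-h_t,0\}$, which is even in $p$, only on the support of $b_t$, and there by a bounded amount. At infinity, $e_-$ is bounded and supported in $\Omega_t$. So the right-hand side tends to zero by \eqref{eq:flux}, and
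\begin{equation}\label{eq:bf}
\cE_t(f_t)+\int b_tf_t=\cE_0(f_0)+\int_0^t\!\!\int(\partial_sU+\cD_sb)f_s\di s\;.
\end{equation}

\paragraph{Closing the bootstrap:}
Combining \eqref{eq:E}, \eqref{eq:bm} and \eqref{eq:bf},
\[
\Xi(t)=\int_0^t\bE_s\Big[\int(\partial_sU+\cD_sb)\,\nu+\int J\cdot K*\rho_\nu+\int f_s\,\nabla_pb\cdot K*\rho_\nu\Big]\di s\;.
\]
Since $f\nabla_pe=-c_0\nabla_pe_-$ integrates to zero in $p$, we have $\int f\nabla_pb\di p=-j$. By \eqref{eq:cont}, $\partial_s\varphi(y)=\int K(y-x)\cdot j(x)\di x$. As $K$ is odd, the last term in the bracket equals $\int\rho_\nu\,\partial_s\varphi$. Fubini's theorem applies here, because $|K|*|j|\le C(1+|\log d|)$ and $\rho_\nu\in L^1\cap L^{5/3}$.

Now $\partial_sU+\partial_s\varphi+\cD_sb=\cD_se$. Lemma~\ref{lem:global} and \eqref{eq:coercive} therefore yield
\[
\Xi(t)=\int_0^t\bE_s\Big[\int\nu\,\cD_se+\int J\cdot K*\rho_\nu\Big]\di s\le C\int_0^t\Xi(s)\di s\;.
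\]
Thus $\Xi$ is continuous, and $\Xi=0$ by Gr\"onwall's lemma. The set $\{e_t=0\}$ is null by (c), so \eqref{eq:coercive} forces $g=f_t$ almost surely for almost every $t$. By continuity, $m_t=f_t$ for all $t$, and then $E(t)=\cE_t(f_t)$. These limits do not depend on the subsequence, so the whole sequence converges.

\paragraph{Strong convergence:}
The family $\{\one_{\Omega_t}\}$ is compact in $L^1$, and $m_{N,t}\le c_0$. Hence
\[
\alpha_N:=\sup_t\Big(1-\int_{\Omega_t}m_{N,t}\Big)\to0\;.
\]
The marginal $m^{(k)}_{N,t}$ has mass at least $1-k\alpha_N$ on $\Omega_t^k$, where it is at most $(1+o(1))f_t^{\otimes k}$ by \eqref{eq:Pauli}. This proves its convergence in $L^1$.

Finally, let $O:=\Op(\one_{\Omega_t})$ and $\gamma:=\gamma_{N,t}$. Both operators lie between $0$ and $1$ and have trace $N$. Therefore
\[
\tr\gamma(1-O)=\tr(1-\gamma)O\le N\alpha_N\;.
\]
Writing $\gamma-O=\gamma(1-O)-(1-\gamma)O$, we obtain
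\[
\tr|\gamma-O|\le\|\gamma^{1/2}\|_\HS\,\|\gamma^{1/2}(1-O)\|_\HS+\|(1-\gamma)O^{1/2}\|_\HS\,\|O^{1/2}\|_\HS\le2N\alpha_N^{1/2}\;.
\]
This completes the proof of \eqref{eq:main}.
\end{proof}

\end{document}
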